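\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{Dem}[1][]{\par\smallskip\noindent\textsf{\textbf{Proof #1 --}} }{\hfill$\rhd$\par\medskip}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sa}{\mathsf a}
\newcommand{\sQ}{\mathsf Q}

\begin{document}

\begin{center}
{\LARGE\sffamily Weak universality of the KPZ equation\\[2mm] without regularity of the nonlinearity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
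\end{center}

\bigskip

\begin{center}
\begin{minipage}{0.85\textwidth}\small
\textsf{\textbf{Abstract.}} We prove that the weakly asymmetric growth model of Hairer \& Quastel converges to the KPZ equation for every continuous nonlinearity of size $e^{o(p^2)}$. No symmetry is assumed, and space is the circle or the line. The estimates involve no modulus of continuity, so they also cover arbitrarily fine regularizations of a measurable nonlinearity. The proof applies Stroock's formula to the solution itself, scale by scale. It also rests on the fact that the linearized equation is close to the heat equation, although its drift obeys no bound.
\end{minipage}
\end{center}

\section{Introduction}

\noindent\S1. {\it The growth model.} Let $\xi$ be a spacetime white noise over $\R/\mathbb Z$ or $\R$. Let $\rho\in C_c^\infty(\R^2)$ have unit integral and set $\rho_\eps(t,x)=\eps^{-3}\rho(\eps^{-2}t,\eps^{-1}x)$. Hairer \& Quastel \cite{HQ} studied the equation
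\begin{equation}\label{EqModel}
\p_th_\eps=\p_x^2h_\eps+\eps^{-1}F\big(\sqrt\eps\,\p_xh_\eps\big)+\rho_\eps*\xi .
\end{equation}
It describes on a large scale an interface whose speed depends weakly on its slope. The weak universality conjecture predicts that $F$ survives in the limit only through the coupling constant $a$ of the KPZ equation $\p_tH=\p_x^2H+a(\p_xH)^2+\xi$. That equation is understood in the Hopf--Cole sense: the function $\Theta=(e^{aH}-1)/a$, read as $H$ if $a=0$, solves the It\^o equation $\p_t\Theta=\p_x^2\Theta+(1+a\Theta)\xi$.

\smallskip

\noindent\S2. {\it Earlier work.} Convergence on the circle was proved in \cite{HQ} for even polynomials $F$. Hairer \& Xu \cite{HX} extended it to even functions of class $C^{7+}$, and Kong \& Zhao \cite{KZ} to the class $C^{2+}$. Kong, Wang \& Xu \cite{KWX} allowed Poisson noise and other smoothing operators. These works expand $F$ to second order around the solution of the linear equation, which is why they stop at two derivatives.

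Gubinelli \& Perkowski \cite{GP} and Yang \cite{Y1} reach Lipschitz nonlinearities, for a modified equation that has a Gaussian invariant measure. Yang \cite{Y2} treats the whole line, for lattice equations with polynomial nonlinearities and explicit invariant measures. No such measure is available for \eqref{EqModel}.

The regularity of $F$, its symmetry, and unbounded space are problems 1, 4 and 6 of \cite[Section 1.3]{HQ}. Both \cite{HQ} and \cite{HX} suggest that Lipschitz continuity should be enough, and \cite{HX} singles out $F(p)=|p|$.

\smallskip

\noindent\S3. {\it The result.} We show that no regularity is needed. To express this we let $F=F_\eps$ depend on $\eps$ in \eqref{EqModel}. Let $P$ be the heat kernel on the line, and let $\mathsf X$ be a centred Gaussian variable of variance $\sigma^2=\|\p_xP*\rho\|^2_{L^2(\R^2)}$. By a solution of \eqref{EqModel} we mean a continuous viscosity solution \cite{CIL}. On the circle it exists and is unique. On the line we ask that it be $o(|x|)$ at infinity, locally uniformly in time, and the theorem applies to every such solution.

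\begin{thm}\label{ThmMain}
Let $F_\eps$ be continuous functions with $\sup_{\eps,p}e^{-\kappa p^2}|F_\eps(p)|<\infty$ for every $\kappa>0$. Assume that $F_\eps\to F$ in the sense of distributions, and set
$$
a=\frac1{2\sigma^4}\,\E\big[F(\mathsf X)(\mathsf X^2-\sigma^2)\big].
$$
There are constants $C_\eps,V_\eps$ with the following property. Let $h_\eps$ be solutions of \eqref{EqModel} whose initial conditions are deterministic, continuous, uniformly bounded, and converge locally uniformly to $h_0$. Let $H_\eps$ be the Hopf--Cole solution with coupling $a$, initial condition $h_0$ and white noise $\xi(t,x-V_\eps t)$. Then
$$
h_\eps(t,x-V_\eps t)-C_\eps t-H_\eps(t,x)\longrightarrow0
$$
in probability, locally uniformly in $t\ge0$ and $x$. If the $F_\eps$ are even and $\rho$ is even in $x$, then $V_\eps=0$.
\end{thm}

The law of $H_\eps$ does not depend on $\eps$. Taking $F_\eps=F$ covers $|p|^\gamma$ for every $\gamma>0$, and nowhere differentiable functions. One can also take any measurable $F$ with the stated growth, and mollify it at a scale as small as one likes in terms of $\eps$.

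\smallskip

\noindent\S4. {\it Our strategy.} Bailleul \& Bruned \cite{BB} build the renormalized model of the generalized KPZ equation from two observations. First, Stroock's formula reduces the study of a functional of the noise to the expectations of its Malliavin derivatives. Second, the edges that enter a small subdiagram of such an expectation can be re-expanded around one point, and the first Taylor terms are the counterterms.

Neither observation requires a polynomial. In Lemma \ref{LemStroock} the subdiagram is replaced by any functional of the noise in a box. We apply it to the exact solution started at time $-r^2$, and we telescope over dyadic $r$. The Stroock kernels of orders $0$, $1$ and $2$ give the vertical speed, the horizontal speed and the coupling constant. What remains decays fast enough to disappear from the equation of the Hopf--Cole transform. The function $F$ is never expanded.

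To compare two consecutive scales we need to control the linearized equation, whose drift involves $F'$. Translations and dilations provide a few approximate solutions of that equation in which $F'$ does not appear. They suffice to show that it is close to the heat equation at small scales. An induction carries this to large scales.

Several other tools are borrowed. The use of the Hopf--Cole transform goes back to Bertini \& Giacomin \cite{BG}. Proposition \ref{PropBG} plays the role of the second order Boltzmann--Gibbs principle of Gon\c calves \& Jara \cite{GJ}. Furlan \& Gubinelli \cite{FG} used Malliavin calculus for weak universality with smooth nonlinearities. We use Evans' perturbed test functions \cite{Ev}, the generator of dilations as in B\'enilan \& Crandall \cite{BC}, the approximate integration by parts of Hairer \& Mattingly \cite{HM}, and a dyadic martingale decomposition in the spirit of Peligrad \& Utev \cite{PU}. Fixing counterterms by a condition at the largest scale is familiar from the renormalization group, see for instance \cite{Du}.

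\medskip

\noindent\textbf{Organisation of the work.} Section \ref{SecMicro} studies the linearized equation at small scales and proves the Gaussian expansion. Section \ref{SecConv} contains the induction on scales, the choice of counterterms and the proof of Theorem \ref{ThmMain}.

\medskip

\noindent\textbf{Notations.} {\it We write $\p=\p_x$, $\Delta=\p_x^2$, $P_t=e^{t\Delta}$, and
$$
\delta=\sqrt\eps,\qquad\Lambda=\log(1/\delta),\qquad\ell=\Lambda^2,\qquad\mu=\delta^{0.9}.
$$
The parameter $\delta$ is small. A \emph{scale} is a number $2^k\ell$ with $k\ge-1$ an integer. The norm $\|\cdot\|$ of a function is its supremum in space. We denote by $\cF_t$ the filtration of the noise, by $\E_t$ the conditional expectation, by $D_\theta$ the Malliavin derivative in the direction $\theta$, and by $\diamond$ the Wick product.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\delta^M)$ for every $M$. We write $G\prec B$, or $G=O_\prec(B)$, if $|G|\le\delta^{-\kappa}B$ w.o.p.\ for every $\kappa>0$. We call $G$ \emph{negligible} if $G\prec\delta^M$ for every $M$, and \emph{moderate} if there is a $C$ such that $\|G\|_{L^p(\Omega)}\lesssim_p\delta^{-C}$ for all $p$. These statements are uniform in base points, scales and interpolation parameters.

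If $G$ is moderate and $B$ is at least a power of $\delta$, then $G\prec B$ is equivalent to $\|G\|_{L^p(\Omega)}\prec B$ for all $p$. Such bounds therefore pass to integrals and conditional expectations. By a union bound on a grid, they also pass to suprema of fields with moderate H\"older norms.}

\section{The microscopic equation}\label{SecMicro}

\subsection{The setting}

Until the proof of Theorem \ref{ThmMain} we work with times $|t|\le\delta^{-5}$ on the circle $\T_N$ of length $N\in\{\delta^{-2},\delta^{-30}\}$, with a white noise $\xi$. The mollifier $\rho$ has unit integral, support in $(0,1)\times(-1,1)$, and derivatives bounded uniformly in $\delta$. The function $F$ is smooth and compactly supported, with $\|F\|\prec1$. {\it We assume no bound on its derivatives.}

Set $\eta=\rho*\xi$ and $X=\p P*\eta$. Let $Y$ be an adapted solution of $(\p_t-\Delta)Y=\eta$ with $\p Y=X$. We consider smooth solutions of
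\begin{equation}\label{EqU}
(\p_t-\Delta)u=\delta F(X+\p u),
\end{equation}
and write $h=Y+u$ and $q=\p h$. Duhamel's formula gives the deterministic bounds
\begin{equation}\label{EqDuhamel}
\|u(t)-P_{t-s}u(s)\|\prec\delta(t-s),\qquad\|\p u(t)-\p P_{t-s}u(s)\|\prec\delta\sqrt{t-s}.
\end{equation}

The linearized operator is $\cL=\p_t-\Delta-\delta F'(q)\p$. Its flow $S_{t,s}$ is the transition kernel of a diffusion that runs backward in time. With $\lambda=\p_th=\p q+\eta+\delta F(q)$, direct computation gives
\begin{equation}\label{EqIdentities}
\begin{gathered}
\cL q=\p\eta,\qquad\cL\lambda=\p_t\eta,\qquad\cL(q^2)=2q\,\p\eta-2(\p q)^2,\\
\cL(h-xq)=2\p q+\eta-x\,\p\eta+\delta F(q).
\end{gathered}
\end{equation}

We also need a version of $h$ driven by a noise that is white in time. Set
$$
\sQ f(t)=\int_0^1P_{1+\tau}f(t-\tau)\,d\tau,\qquad\hat Y(t)=\E_tY(t+1),\qquad\hat h=\hat Y+\sQ u,
$$
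and $\hat X=\p\hat Y$, $\hat q=\p\hat h$. The function $\varrho=(P*\rho)(1,\cdot)$ has unit integral. With $\varrho\,*$ denoting convolution in space,
\begin{equation}\label{EqHat}
(\p_t-\Delta)\hat h=\delta\Phi+\varrho*\xi,\qquad\Phi(t)=\sQ F(q)(t)=\delta^{-1}\big(P_1u(t)-P_2u(t-1)\big).
\end{equation}
The first formula for $\Phi$ shows that $\Phi\prec1$. The second shows that $\Phi$ is a Lipschitz function of $u$. A Fourier series gives $\E\hat X^2=\frac12\|\varrho\|_{L^2}^2-\frac1{2N}$.

\subsection{The linearized flow at small scales}

We first record that $X$ is rarely degenerate.

\begin{lem}\label{LemNoise}
Let $M,\kappa>0$ and $\beta=\delta^\kappa$. Let $\varsigma=\delta^{\kappa'}$ with $\kappa'>0$ small enough. The following hold with probability $1-O(\delta^M)$.
\begin{itemize}
\item[(i)] The fields $X,\eta$ and their derivatives up to order $5$ are bounded by $\Lambda$.
\item[(ii)] There is no space interval of length $\varsigma$ on which $|\p X|\le\beta$.
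\item[(iii)] In each unit square, the set $\mathcal D=\big\{|\p X|\le\beta,\ \min(|\p^2X|,|\p_tX|)\le\beta\big\}$ is covered by at most $\varsigma^{-1/10}$ discs of radius $\varsigma^2$.
\end{itemize}
\end{lem}

\begin{Dem}
Gaussian tail bounds give (i) w.o.p., for derivatives up to any fixed order.

Take $n$ points of a bounded square at mutual distances at least $\varsigma^2/4n$. Any polynomial $Q$ can be written $\p\rho*\tilde Q$ for a polynomial $\tilde Q$. For a suitable cutoff $\omega$, the direction $\theta=(\p_t-\Delta)(\omega\tilde Q)$ then gives $D_\theta X=Q$ on the square. By Hermite interpolation we can thus prescribe the values of $D_\theta(\p X,\p^2X,\p_tX)$ at the $n$ points to be any unit vector, with $\|\theta\|_{L^2}\le\varsigma^{-C(n)}$. The covariance matrix of these $3n$ Gaussian variables is therefore at least $\varsigma^{2C(n)}$.

Let $G$ be $(\p X,\p^2X)$ or $(\p X,\p_tX)$, with the maximum norm. Suppose that $\{|G|\le3\beta\}$ has a connected subset of diameter at least $\varsigma^2$ in a unit square. One of its two projections contains $n$ consecutive points of $\frac{\varsigma^2}{4n}\mathbb Z$. Rounding the other coordinate to $\frac\beta\Lambda\mathbb Z$ gives $n$ grid points where $|G|\le4\beta$. By a union bound this has probability at most $\varsigma^{-C'(n)}(\Lambda/\beta)^n\beta^{2n}$. Choosing $n$ large and then $\kappa'$ small excludes it in all the squares. Property (ii) follows in the same way, from $n$ points with a common time coordinate.

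Now cut a unit square into squares of side about $\varsigma^{1/30}$. On each of them $G$ is within $\beta$ of a Taylor polynomial $Q$ of degree $d=d(\kappa,\kappa')$. In that square the set $\{|Q|\le2\beta\}$ has at most $C(d)$ connected components, by Milnor's bound for semialgebraic sets \cite{Mi}. These components cover $\{|G|\le\beta\}$ and lie in $\{|G|\le3\beta\}$, so they have diameter less than $\varsigma^2$. This gives (iii).
\end{Dem}

Schauder estimates give no bound on $\p^2u$ in terms of $\|F\|$. The identities \eqref{EqIdentities} do.

\begin{lem}\label{LemC2}
For every $M$ there are $\kappa>0$ and an event of probability $1-O(\delta^M)$ on which the following holds. Every solution with $\|\p u\|\lesssim\mu$ on $[s,t]$ and $\|\p^2u(s)\|\le1$ satisfies
$$
\|\p^2u(t)\|\le\|\p^2u(s)\|+\delta^\kappa.
$$
\end{lem}

\begin{Dem}
We work on the event of Lemma \ref{LemNoise} with $\beta=\delta^{0.1}$, and write $\iota=\|\p^2u(s)\|$. By continuity in time we may assume $\|\p^2u\|\le3$ on $[s,t]$. Translate the point under study to the origin, and let $q_0,m,\eta_0$ be the values there of $X,\p X,\eta$. Let $z_\tau$ be the backward spacetime diffusion started at the origin, with expectation $\mathbf E$. For smooth $f$ and a stopping time $\mathsf T$ at which $z$ has not gone past the initial time,
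\begin{equation}\label{EqDynkin}
f(0)=\mathbf Ef(z_{\mathsf T})+\mathbf E\int_0^{\mathsf T}\cL f(z_\tau)\,d\tau.
\end{equation}

\textbf{(a) The case $|m|\ge\beta/2$.} Let $b=\delta^{0.3}$ and $T_0=\delta^{0.7}$. Stop the diffusion at time $T_0$, or earlier if it reaches $|x|=b$ or the initial time. On the corresponding box, Taylor's formula and \eqref{EqDuhamel} give
$$
q=q_0+mx+O_\prec(b^2),\qquad h-h(0)=q_0x+\tfrac12mx^2+(m+\eta_0)t+O_\prec(b^3).
$$
Consider
$$
\mathcal E=m\big(h-h(0)-xq-(m+\eta_0)t\big)+\tfrac12(q-q_0)^2.
$$
The two expansions give $\mathcal E\prec b^3$, and \eqref{EqIdentities} gives $\cL\mathcal E=-g^2+O_\prec(b)$ with $g=\p q-m$. Hence $\mathbf E\int_0^{\mathsf T}g^2\prec b^3$.

Next apply \eqref{EqDynkin} to $(q-q_0)^2$. Its mean at time $\mathsf T$ is $\prec m^2T_0+b^3$, and it is at least $m^2b^2/4$ when $|x|=b$. So the diffusion leaves through the sides with probability $\prec T_0/b^2+b/m^2\prec\delta^{0.1}$.

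Since $g=\lambda-\eta_0-m+O_\prec(b)$, formula \eqref{EqDynkin} for $\lambda$ gives $g(0)=\mathbf Eg(z_{\tau\wedge\mathsf T})+O_\prec(b)$. Average this over $\tau\in[0,T_0]$. The event $\tau<\mathsf T$ contributes $\prec(b^3/T_0)^{1/2}=\delta^{0.1}$. The sides contribute $\prec\delta^{0.1}$, because $g\prec1$. The initial time contributes at most $\iota+O_\prec(b)$. Thus $|\p^2u(0)|=|g(0)|\le\iota+O_\prec(\delta^{0.1})$.

\textbf{(b) The case $|m|<\beta/2$.} Let $J$ be the component of $\{|\p X(0,\cdot)|<\beta\}$ containing $0$. It has length at most $\varsigma$. Use the box with base $J$ and height $T_0=\beta/2\Lambda$. On this box $|q-q_0|\lesssim\beta$, so \eqref{EqDynkin} gives $\mathbf E\int_0^{\mathsf T}(\p q)^2\lesssim\beta^2$. On its sides $\beta/2\le|\p X|\le2\beta$. By (a), we have $|\p q|\le\iota+O_\prec(\beta)$ on the sides, and the same holds at the initial time. The oscillation of $\eta$ on the box is $\prec\varsigma+\beta$. Averaging as before gives $|\p q(0)|\le\iota+O_\prec(\beta^{1/2}+\varsigma)$, which concludes the proof.
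\end{Dem}

\begin{prop}\label{PropSmall}
For all $M,K$ and $\kappa\in(0,1)$ there is an event of probability $1-O(\delta^M)$ on which the following holds. If a solution satisfies $\|\p u\|+\|\p^2u\|\le\delta^\kappa$ on $[s,t]$, with $t-s\le\Lambda^K$, and if $\|\phi\|_{C^5}\le\Lambda^K$, then
$$
\|(S_{t,s}-P_{t-s})\phi\|\le\Lambda^{-K}.
$$
\end{prop}

\begin{Dem}
Use Lemma \ref{LemNoise} with $\beta=\delta^{\kappa/100}$ and $\varsigma\ge\beta$. Set $\Gamma=(q,q^2,\lambda)$ and $\Gamma^0=(X,X^2,\p_tY)$. By \eqref{EqIdentities},
\begin{equation}\label{EqGamma}
|\Gamma-\Gamma^0|+|\cL\Gamma-(\p_t-\Delta)\Gamma^0|\prec\beta^{100}.
\end{equation}
Two of the minors of the matrix $(\p\Gamma^0,\p^2\Gamma^0)$ are $2(\p X)^3$ and $\p X\,\p\p_tX-\p^2X\,\p_tX$. Outside $\mathcal D$ one of them has modulus at least $\beta^9$: the first if $|\p X|\ge\beta^3$, and the second otherwise.

Take $s=0$ and $w=S_{\cdot,0}\phi$. It suffices to bound $w-P_t\phi$ from above at $x=0$. The function $\Psi=P_t\phi+2\Lambda^{-3K}(x^2+2t)$ solves the heat equation. It dominates $w$ for $t=0$ and for $|x|\ge\Lambda^{2K}$. We work on $|x|\le\Lambda^{2K}+1$, where $\mathcal D$ is covered by $n\prec\varsigma^{-1/10}$ discs of radius $\varsigma^2$.

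\textbf{Flattening near $\mathcal D$ --} Let $\chi_i$ be a bump function at parabolic scale $\varsigma$, equal to $1$ near the $i$th disc. Set $\chi=\prod_i(1-\chi_i)$ and
$$
\Psi_1=\Psi-\int_0^x(1-\chi)\,\p\Psi+\zeta(t).
$$
The integral is $\prec n\varsigma$. Its image by $\p_t-\Delta$ is $\prec n/\varsigma$ and vanishes outside $n$ time intervals of length $O(\varsigma^2)$. As $n^2\varsigma\prec\varsigma^{0.8}$, we can choose a smooth $\zeta$ such that
$$
\Psi+\varsigma\le\Psi_1\le\Psi+\varsigma^{1/2},\qquad(\p_t-\Delta)\Psi_1\ge\varsigma,
$$
and such that the derivatives of $\Psi_1$ of parabolic order at most $4$ are bounded by $\varsigma^{-5}$. The proposition follows if $w<\Psi_1$.

\textbf{No contact point --} Suppose that $w$ first touches $\Psi_1$ at $z_0=(t_0,x_0)$. If $z_0\in\mathcal D$, then $\p\Psi_1(z_0)=0$. Hence $\cL\Psi_1(z_0)>0$, which is impossible at a first contact.

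If $z_0\notin\mathcal D$, choose $\mathbf c\in\R^3$ and $c_0,c_1\in\R$ such that
$$
\mathbf c\cdot\Gamma^0+c_0+c_1t\qquad\text{and}\qquad\Psi_1+\tfrac\varsigma8\big((x-x_0)^2+t_0-t\big)
$$
have the same value and the same derivatives $\p,\p^2,\p_t$ at $z_0$. This is possible with $|\mathbf c|\prec\beta^{-14}$. Let $b=\beta^{20}$ and consider the box $|x-x_0|\le b$, $(t_0-b^2)_+\le t\le t_0$. On it the two functions differ by $O_\prec(\beta^{-14}b^3)=o(\varsigma b^2)$, and the image of the first by $\p_t-\Delta$ is at least $\varsigma/2$. By \eqref{EqGamma}, the function
$$
\Psi_2=\mathbf c\cdot\Gamma+c_0+c_1t-\varsigma b^2/16
$$
satisfies $\cL\Psi_2>0$ on the box and $\Psi_2(z_0)<w(z_0)$. It dominates $\Psi_1\ge w$ on the parabolic boundary of the box away from $t=0$. At $t=0$ it dominates $\Psi_1-\varsigma\ge w$. This contradicts the maximum principle.
\end{Dem}

In one space dimension this weak closeness implies a smoothing property. Say that $S$ is {\it $(r,\nu)$-diffusive} on a time interval $I$ if
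$$
\big\|(S_{t,s}-P_{t-s})P_{\nu^2r^2}\one_J\big\|\le\nu
$$
for all arcs $J$ and all $s\le t\le s+r^2$ in $I$. Set $\|f\|_r=\sup_xe^{-c_*|x|/r}|f(x)|$, where $c_*>0$ is a small universal constant.

\begin{lem}\label{LemDiffusive}
Let $S$ be $(r,\nu)$-diffusive on $I$, with $\nu$ small and $r\le\nu N$. For $s'\le s\le t$ in $I$ with $t-s\le r^2$, one has $\|S_{t,s}f\|_r\lesssim\|f\|_r$. If moreover $r^2/4\le s-s'\le r^2$, then
$$
\|(S_{t,s}-P_{t-s})S_{s,s'}f\|_r\lesssim\nu^{1/6}\|f\|_r .
$$
The last bound also holds with $P_{r^2/4}$ in place of $S_{s,s'}$. The weight may be centred at any point.
\end{lem}

\begin{Dem}
For a large constant $C$, the diffusion ends more than $Cr$ away from its starting point with probability at most $1/4$, over any time span at most $r^2$. By the strong Markov property it reaches distance $2Cr$ with probability at most $1/3$, and distance $2nCr$ with probability at most $3^{-n}$. So $\int S_{t,s}(x,dy)e^{2c_*|x-y|/r}\lesssim1$, also for the diffusion lifted to $\R$. This gives the first bound.

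Comparing indicators with smoothed indicators shows that the lifted kernels $S_{s,s'}(x,\cdot)$ and $P_{s-s'}(x,\cdot)$ have distribution functions within $O(\sqrt\nu)$ of each other. By the Karlin--McGregor formula \cite{KM}, the ratio $S_{s,s'}(y,\cdot)/S_{s,s'}(x,\cdot)$ is nondecreasing for $x<y$. The total variation distance between these two laws is therefore attained on a half-line. Thus $g=S_{s,s'}f$ satisfies
$$
|g(x)-g(y)|\lesssim\big(|x-y|/r+\sqrt\nu\big)\|f\|,
$$
and so does $g=P_{r^2/4}f$.

It follows that $g$ is within $O(\sqrt\nu\|f\|)$ of $P_{\nu^2r^2}g_0$, for a step function $g_0$ with steps of length about $\sqrt\nu r$ and $\|g_0\|\le\|f\|$. We use diffusivity for the $O(\nu^{-2/3})$ steps within distance $\nu^{-1/6}r$ of $x$, and the tail bound for the others. This gives $\|(S_{t,s}-P_{t-s})g\|\lesssim\nu^{1/3}\|f\|$. The kernel of the operator under study thus has total variation $O(\nu^{1/3})$ and a bounded exponential moment. The Cauchy--Schwarz inequality gives the weighted bound.
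\end{Dem}

\subsection{Local functionals and their Stroock kernels}

Fix a scale $r\le\delta^{-1.9}$ and let $R=\Lambda^3r$. Let $V_r$ be the orthogonal complement in $L^2(\R\times\T_N)$ of the set of $\theta$ such that
\begin{equation}\label{EqFar}
\theta=0\ \text{ on }[-8r^2,0]\times[-R,R],\qquad(\p P*\theta)(-8r^2,\cdot)=0\ \text{ on }[-R,R].
\end{equation}
A moderate random variable is {\it $r$-local} if, up to a negligible error, it is a function of $\{\xi(f):f\in V_r\}$. Conditions \eqref{EqFar} are stable under multiplication by $\one_{t\le-r^2}$, so $\E_{-r^2}$ preserves $r$-locality.

Let $\omega$ be smooth, even in $x$, equal to $1$ on $[-1,1]^2$ and supported in $[-2,2]^2$. Set $\omega_r=\omega(t/R^2,x/R)$ and $e_r=(\p_t-\Delta)(x\omega_r)$. Shifting the noise by $e_r$ adds $1$ to the slope near the origin, and $\|e_r\|_{L^2}\lesssim R^{1/2}$. For an $r$-local $G$ set
$$
\fs_n(G)=\frac1{n!}\,\E\big[G\,\xi(e_r)^{\diamond n}\big]=\frac1{n!}\big\langle\E[D^nG],e_r^{\otimes n}\big\rangle.
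$$
Finally let $\mathsf p_{r}$ be the part of the Wiener integral $(\p P*\xi)(0)$ that comes from times before $-r^2$. It is Gaussian and $\mathsf p_r\prec r^{-1/2}$.

\begin{lem}\label{LemStroock}
Let $G$ be $r$-local with $G\prec B$. Then $\fs_n(G)\prec r^{n/2}B$. For $r'\ge r$ and $k\in\{1,2,3\}$,
$$
\E_{-r'^2}G-\sum_{n<k}\fs_n(G)\,\mathsf p_{r'}^{\diamond n}\prec(r/r')^{k/2}B.
$$
\end{lem}

\begin{Dem}
The first claim is the Cauchy--Schwarz inequality, and it implies the second if $r'\le10R$. Let $r'>10R$. We may assume that $G$ is exactly a function of the $\xi(f)$, $f\in V_r$. Stroock's formula reads $G=\sum_nI_n(f_n)$, with $f_n=\E[D^nG]/n!\in V_r^{\otimes n}$. The conditional expectation replaces $f_n$ by $\Pi^{\otimes n}f_n$, where $\Pi$ restricts an element of $V_r$ to times before $-r'^2$.

We re-expand each incoming edge at the origin. Let $\theta$ be smooth, compactly supported before $-r'^2$, with $\|\theta\|_{L^2}=1$. Set $\Psi=P*\theta$. On the support of $\omega_r$ it solves the heat equation, with $|\p^j\Psi|\lesssim r'^{1/2-j}$ for $j\ge1$. Let $\theta'=(\p_t-\Delta)\big(\omega_r(\Psi-\Psi(0))\big)$. Then $\theta-\theta'$ satisfies \eqref{EqFar}, and Taylor's formula gives
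$$
\|\theta'-\p\Psi(0)\,e_r\|_{L^2}\lesssim(R/r')^{3/2}.
$$
Write $\mathsf p_{r'}=\xi(\pi)$, so that $\p\Psi(0)=\langle\pi,\theta\rangle$. We have shown that $\Pi$ differs from the rank one operator $f\mapsto\langle f,e_r\rangle\pi$ by $O((R/r')^{3/2})$. Both operators have norm $O((R/r')^{1/2})$. This identifies the chaoses of order $1$ and $2$ up to the stated error.

The chaoses of order at least $k$ contribute at most $C_p\|\Pi\|^k\|G\|_{L^p(\Omega)}$ in $L^p(\Omega)$. Indeed, second quantizations of contractions are contractions of $L^p$ \cite[Ch.~4]{Ja}, and the Ornstein--Uhlenbeck semigroup decays in $L^p$ like $e^{-kt}$ on these chaoses \cite[Section 1.4]{Nu}.
\end{Dem}

Let $\Phi_r$ be the value at the origin of $\Phi$, for the solution started from $u=0$ at time $-r^2$. The coefficients $\fs_n(\Phi_\ell)$ are taken at the scale $\ell$.

\begin{lem}\label{LemCoeff}
For $n=0,1,2$ one has $n!\,\fs_n(\Phi_\ell)=\E F^{(n)}(X(0))+o(1)$.
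\end{lem}

\begin{Dem}
By \eqref{EqDuhamel} and Lemma \ref{LemC2} there is a $\kappa>0$ such that $\|\p u\|+\|\p^2u\|\le\delta^\kappa$ on $[-\ell^2,0]$, with probability $1-O(\delta)$. If $F_1'=F$, then
$$
\big(F(q)-F(X)\big)\p X=\p\big(F_1(q)-F_1(X)\big)-F(q)\,\p^2u.
$$
Let $\chi$ be a smooth function of $\delta^{-\kappa/3}\p X$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Multiply the identity by $\chi/\p X$, apply $\sQ$ and integrate by parts. This gives $\sQ\big(\chi\,(F(q)-F(X))\big)\prec\delta^{\kappa/3}$ on that event. At any point, $\chi\ne1$ has probability $O(\delta^{\kappa/3})$. Hence $\|\Phi_\ell-\sQ F(X)(0)\|_{L^2(\Omega)}\prec\delta^{\kappa/6}$. Finally,
$$
\E\big[F(X(z))\,\xi(e_\ell)^{\diamond n}\big]=\big(D_{e_\ell}X(z)\big)^n\,\E F^{(n)}(X(0)),
$$
and $D_{e_\ell}X$ is bounded and equals $1$ on the ball of radius $\Lambda^4$.
\end{Dem}

From now on we assume that
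\begin{equation}\label{EqTuning}
\fs_1(\Phi_\ell)=0,\qquad\sa:=\fs_2(\Phi_\ell)=O(1).
\end{equation}
This will be arranged by a change of frame.

\section{Convergence to the KPZ equation}\label{SecConv}

\subsection{Comparing two scales}

An $\cF_s$-measurable smooth initial condition $\psi$ is {\it tame} if $\|\p\psi\|\lesssim\mu$, and if for every $M$ there is a $\kappa>0$ with $\mathbb P(\|\p^2\psi\|>\delta^\kappa)\lesssim\delta^M$. For a solution started from $\psi$, Lemma \ref{LemC2} shows that $u(t)$ is again tame, once it is replaced by $0$ outside the event where $\|\p u\|\lesssim\mu$ on $[s,t]$. We restart solutions in this way without further comment. Set
$$
[\phi]=\sup_{x,y}\frac{|\phi(x)-\phi(y)|}{1+|x-y|}.
$$
Proposition \ref{PropSmall} and Lemma \ref{LemDiffusive}, with $r=2$, have the following consequence w.o.p., as long as $\|\p u\|\lesssim\mu$. If $\cL w=0$, then
\begin{equation}\label{EqOneStep}
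\begin{aligned}
\|w(t')-w(t)\|&\lesssim[w(t)]&&(t\le t'\le t+3),\\
\|w(t'')-P_{t''-t'}w(t')\|&\le\Lambda^{-10}[w(t)]&&(t+1\le t'\le t''\le t+3).
\end{aligned}
\end{equation}

Our induction hypothesis is the following.

\smallskip
\noindent\textsf{\textbf{Condition $\mathsf H(\bar r)$.}} {\it For every tame initial condition at time $s$ and every continuous $\cF_s$-measurable $\phi$ with $[\phi]\le1$, one has w.o.p., for $0\le t-s\le\bar r^2$,}
$$
\|\p u(t)\|\lesssim\mu,\qquad[S_{t,s}\phi]\lesssim1,\qquad\|(S_{t,s}-P_{t-s})\phi\|\lesssim1+\Lambda^{-3}\sqrt{t-s}.
$$

Condition $\mathsf H(\ell)$ follows from \eqref{EqDuhamel} and from summing \eqref{EqOneStep} over $\ell^2=\Lambda^4$ steps. In the rest of this subsection we assume $\mathsf H(\bar r)$ for a scale $\bar r\in[\ell,\delta^{-1.78}]$.

For each $1\le r\le\bar r$, the flow is then w.o.p.\ $(r,1/\Lambda)$-diffusive on $[s,s+\bar r^2]$. For $r\le\Lambda^3$ this is Proposition \ref{PropSmall}. For larger $r$ the test functions have $[\phi]\lesssim\Lambda/r$. We apply $\mathsf H(\bar r)$ to starting times in $s+\mathbb N$ and arcs with integer endpoints, and get an error $O(\Lambda^{-2})$. Passing to all times and arcs costs $O(\Lambda/r)$, by \eqref{EqOneStep}.

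\smallskip

For a solution started from $\psi$ at time $-r^2$ we consider observables
$$
O_r[\psi]=\mathsf e(\mathsf b\delta U_r)\,\cG,\qquad U_r=\hat h(0,0)-P_{r^2}\hat Y(-r^2)(0)-\psi(0)-\delta\bar cr^2.
$$
Here $\cG$ is a polynomial of degree at most $2$ in the values of $\Phi$ and $\hat q$ at the origin, with coefficients $\prec1$. The function $\mathsf e$ is smooth, compactly supported, and equal to $\exp$ on $[-1,1]$. The numbers $\bar c$ and $\mathsf b=O(1)$ are deterministic. We require that either $\mathsf b=0$, or $U_r\prec r^{1/2}$ for all $r\le\bar r$ and all tame $\psi$. In both cases one has w.o.p.
\begin{equation}\label{EqRestart}
O_{2r}[\psi]=J\,O_r[u(-r^2)],
\end{equation}
for a bounded $\cF_{-r^2}$-measurable $J$ with $J-1\prec\delta r^{1/2}$. With $\mathsf D_r=\E_{-r^2}\big[O_{2r}[0]-O_r[0]\big]$ we have the telescoping sum over scales
\begin{equation}\label{EqTelescope}
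\E_{-r^2}O_r[0]=\E_{-r^2}\Big[O_\ell[0]+\sum_{\ell\le r'<r}\mathsf D_{r'}\Big].
\end{equation}

\begin{lem}\label{LemLocal}
The variable $O_r[0]$ is $r$-local for $r\le\bar r$. So are $O_{2r}[0]$ and $\mathsf D_r$ if $2r\le\bar r$. For tame $\psi$, the variable $O_r[\psi]$ is, up to a negligible error, a function of $\cF_{-r^2}$ and of the noise in $[-r^2,0]\times[-\Lambda^3r,\Lambda^3r]$.
\end{lem}

\begin{Dem}
Let $\theta$ satisfy \eqref{EqFar}, with $\|\theta\|_{L^2}\le1$. The energy estimate gives $\|\p P*\theta(t)\|_{L^2}\le1$. By the Gaussian decay of $P$, the function $P*\theta$ is constant on $[-5r^2,0]\times[-R/2,R/2]$, up to a negligible error. Our observables do not see this constant, so we subtract it. Then $D_\theta Y$, $D_\theta\hat Y$ and $\rho*\theta$ have negligible norms $\|\cdot\|_r$ on $[-4r^2,0]$. If $s$ is the initial time,
$$
D_\theta h(t)=S_{t,s}D_\theta Y(s)+\int_s^tS_{t,t'}(\rho*\theta)(t')\,dt'.
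$$
By Lemma \ref{LemDiffusive} and \eqref{EqHat}, the derivative of the observable is negligible, uniformly in $\theta$. It is moderate by the maximum principle. The Gaussian Poincar\'e inequality in the directions $V_r^\perp$ gives locality. The last claim follows in the same way, using only directions supported after time $-r^2$.
\end{Dem}

The next estimate trades a variation of the initial condition for a variation of the noise.

\begin{prop}\label{PropIBP}
Let $\ell\le r\le\bar r$ and $s=-r^2$. Let $\psi$ be tame, and let $\phi$ be $\cF_s$-measurable with $[\phi]\le1$. Denote by $\dot O$ the derivative of $O=O_r[\psi]$ in the direction $\phi$. If $\E_{s/4}O\prec B$ with $B\ge\delta^{10}$, then
$$
\E_s\dot O\prec r^{1/2}B.
$$
\end{prop}

\begin{Dem}
We may assume $\phi(0)=0$. Then $\dot O=\mathcal O(S_{\cdot,s}\phi)$ for a linear form $\mathcal O$, and $|\mathcal O(w)|$ is at most a moderate variable times $\sup_{-1\le t\le0}\|w(t)\|_r$. Let $\theta$ be supported in the times $[s,-2]$. Since $P*\rho*\theta$ solves the heat equation after time $-1$, we have $D_\theta O=\mathcal O(D_\theta h)$. Thus
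\begin{equation}\label{EqControlled}
\dot O+D_\theta O=\mathcal O(w),\qquad\text{where}\quad\cL w=\rho*\theta,\quad w(s)=\phi.
\end{equation}

We choose $\theta$ to make $w$ small. Cut $[s,s/2]$ into $n=\lceil\Lambda^2\rceil$ intervals $[t_i,t_{i+1}]$ of length $l^2$, so that $l\ge\Lambda/2$. Let $m_i$ be their midpoints. On the $i$th interval set
$$
\theta(t)=-\frac1{l^2/4-1}\,P_{t-m_i}w(m_i)\qquad\text{for }m_i+l^2/4\le t\le t_{i+1}-1,
$$
and $\theta=0$ otherwise. This control is adapted. We have $w(m_i)=S_{m_i,t_i}w(t_i)$ and
\begin{align*}
w(t_{i+1})={}&(S_{t_{i+1},m_i}-P_{l^2/2})w(m_i)+\int_{m_i}^{t_{i+1}}(S_{t_{i+1},t}-P_{t_{i+1}-t})(\rho*\theta)(t)\,dt\\
&+P_{l^2/2-1}\big(P_1w(m_i)-\varrho*w(m_i)\big).
\end{align*}
Lemma \ref{LemDiffusive} at scale $l$ applies to the first two terms. The third is $O(\|w(t_i)\|_l/l)$, since $\varrho$ has unit integral. So w.o.p.\ $\|w(t_{i+1})\|_l\le\frac12\|w(t_i)\|_l$, for every centre of the weight. It follows that $w(s/2)$ is negligible and that $|\theta(t,x)|\lesssim l^{-2}(l+|x|)$.

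Now set $\theta$ to zero for $|x|>R=\Lambda^3r$, and truncate its values at a large multiple of $R/l^2$. The first operation changes $w$ by a negligible amount in the norm $\|\cdot\|_r$. The second has no effect w.o.p. The new control is adapted and obeys the deterministic bound $\|\theta\|_{L^2}\prec r^{1/2}$. The right hand side of \eqref{EqControlled} is negligible, and moderate by the maximum principle. Gaussian integration by parts in the noise after time $s$ gives
$$
\E_sD_\theta O=\E_s\big[O\,\xi(\theta)\big]=\E_s\big[\xi(\theta)\,\E_{s/4}O\big],
$$
where the It\^o integral $\xi(\theta)$ is $\prec r^{1/2}$.
\end{Dem}

\begin{cor}\label{CorStep}
Let $\gamma\in\{1,3/2\}$ and $A\ge1$. Assume that $\E_{-r^2}O_r[\psi]\prec Ar^{-\gamma}$ for all scales $r\le\bar r$ and all tame $\psi$. Then for $\ell\le r\le\bar r$ and tame $\psi$,
$$
\E_{-r^2}\big[O_r[\psi]-O_r[0]\big]\prec A\mu r^{1/2-\gamma}.
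$$
The same bound holds for $\mathsf D_r$ if $r<\bar r$.
\end{cor}

\begin{Dem}
By \eqref{EqRestart} we have $\E_{-r^2/4}O_r[\tau\psi]\prec Ar^{-\gamma}$ for $\tau\in[0,1]$. Apply Proposition \ref{PropIBP} in the direction $\psi$ and integrate over $\tau$. The bound on $\mathsf D_r$ then follows from \eqref{EqRestart}, since $\delta\le\mu$.
\end{Dem}

\subsection{Induction on scales}

\begin{prop}\label{PropPhi}
Assume $\mathsf H(\bar r)$ for a scale $\bar r\in[\ell,\delta^{-1.78}]$, and let $\bar c=\E\Phi_{\bar r}$. For all scales $r\le\bar r$ and all tame initial conditions at time $-r^2$,
$$
\E_{-r^2}\Phi(0,0)-\bar c\prec r^{-1}.
$$
Moreover $\bar c-\E\Phi_\ell\prec\mu$.
\end{prop}

\begin{Dem}
Take $\mathsf b=0$ and $\cG=\Phi-\bar c$. The hypothesis of Corollary \ref{CorStep} holds trivially with $\gamma=1$ and $A=\bar r$. Suppose that it holds for some $A$. By the choice of $\bar c$, the means of $O_\ell[0]$ and of all the $\mathsf D_{r'}$ add up to zero. In \eqref{EqTelescope}, apply Lemma \ref{LemStroock} with $k=2$ to $O_\ell[0]$, using \eqref{EqTuning}, and with $k=1$ to the other terms. We get
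$$
\E_{-r^2}O_r[0]\prec r^{-1}+\sum_{r'<r}A\mu r'^{-1/2}(r'/r)^{1/2}+\sum_{r'\ge r}A\mu r'^{-1/2}\prec r^{-1}+A\mu r^{-1/2}.
$$
Corollary \ref{CorStep} extends this to tame $\psi$; at the scale $\ell/2$ the bound is trivial. Since $\mu\bar r^{1/2}\le\delta^{0.01}$, we may replace $A$ by $1+\delta^{0.01}A$. A bounded number of iterations gives $A=1$. The last claim follows from $\bar c-\E\Phi_\ell=\sum_r\E\mathsf D_r$.
\end{Dem}

Bounds on conditional expectations give bounds on time integrals. In the next statement $r_0\le r_1$ are scales, and $r(t)$ is the largest scale not exceeding $\min(r_1,\sqrt t)$.

\begin{lem}\label{LemAverage}
Let $\mathcal R(t,x)$, $t\ge0$, be adapted and moderate, and let $\varphi_t$ be deterministic with $\|\varphi_t\|_{L^1}\lesssim1$. Assume that w.o.p.\ $|\mathcal R|\le B_0$, and that for $t\ge r_0^2$ and scales $r_0\le r\le r(t)$ one has w.o.p.
$$
\big|\big\langle\varphi_t,\mathcal R(t)-\E_{t-r_0^2}\mathcal R(t)\big\rangle\big|\le B_1(t),\qquad|\E_{t-r^2}\mathcal R(t,x)|\le B(r),
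$$
with deterministic $B_0,B_1,B$. Then w.o.p., up to a negligible error,
\begin{align*}
\Big|\int\langle\varphi_t,\mathcal R(t)\rangle dt\Big|\lesssim{}&\Lambda r_0\Big(\int B_1^2\Big)^{1/2}+\Lambda\sum_rrB(r)\Big(\int\|\varphi_t\|_{L^1}^2dt\Big)^{1/2}\\
&+B_0\int_{t<r_0^2}\|\varphi_t\|_{L^1}dt+\int_{t\ge r_0^2}B(r(t))\|\varphi_t\|_{L^1}dt .
\end{align*}
One can always take $B_1(t)$ to be $2B_0\|\varphi_t\|_{L^1}$ plus a negligible term.
\end{lem}

\begin{Dem}
For $t\ge r_0^2$ write
$$
\mathcal R=(\mathcal R-\E_{t-r_0^2}\mathcal R)+\sum_{r_0\le r<r(t)}(\E_{t-r^2}\mathcal R-\E_{t-4r^2}\mathcal R)+\E_{t-r(t)^2}\mathcal R.
$$
Tested against $\varphi_t$, each bracket is an adapted process $M(t)$ with $\E_{t-l^2}M(t)=0$, where $l=r_0$ or $l=2r$. It satisfies w.o.p.\ a deterministic bound $|M(t)|\le b(t)$. For fixed $t$, the $M(t+nl^2)$ are martingale differences. Truncating them at $b$ and recentering makes a negligible error. Azuma's inequality then bounds their sum w.o.p.\ by $\Lambda(\sum_nb(t+nl^2)^2)^{1/2}$. Integrating over $t\in[0,l^2)$ gives $\Lambda l(\int b^2)^{1/2}$.
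\end{Dem}

\begin{prop}\label{PropInduction}
In the setting of Proposition \ref{PropPhi}, Condition $\mathsf H(L)$ holds for $L=\delta^{-0.06}\bar r$. Moreover, for a tame initial condition $\psi$ at time $0$,
\begin{align}
\sup_{t\le L^2}\|\p u(t)-\p P_t\psi\|&\prec\delta^{0.94},\label{EqGradient}\\
\|u(t)-P_t\psi-\delta\bar ct\|&\prec\delta(1+\sqrt t)\qquad(t\le\bar r^2).\label{EqHeight}
\end{align}
\end{prop}

\begin{Dem}
\textbf{(a) The solution.} Let $\tau$ be the first time at which $\|\p u\|\ge\|\p\psi\|+\mu$. Set
$$
\mathcal R(t)=\one_{\{t\ge1,\ \tau>t-\bar r^2\}}\big(\Phi(t)-\bar c\big).
$$
On the event in the indicator, $\mathsf H(\bar r)$ shows that the solution stays tame up to time $t$. By Proposition \ref{PropPhi}, Lemma \ref{LemAverage} applies with $r_0=\ell$, $r_1=\bar r$, $B_0\prec1$ and $B(r)\prec1/r$. For $1\le t\le\tau$,
$$
\sQ u(t)=P_{t-1}\sQ u(1)+\delta\bar c(t-1)+\delta\int_1^tP_{t-t'}\mathcal R(t')\,dt'.
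$$
The integral is $\prec\sqrt t+t/\bar r$. For its gradient we use $\|\p P_t\|_{L^1}\lesssim t^{-1/2}$, and bound the last unit of time directly. The gradient is then $\prec1+\sqrt t/\bar r$. By \eqref{EqDuhamel}, both $\sQ u(1)-P_2\psi$ and $u(t+1)-\sQ u(t)$ are $\prec\delta$ in $C^1$. This proves \eqref{EqGradient} and \eqref{EqHeight} up to time $\tau$. As $\delta^{0.94}\ll\mu$, we have $\tau>L^2$ w.o.p.

\textbf{(b) The linearized flow.} Let $w=S_{\cdot,0}\phi$ with $[\phi]\le1$. By \eqref{EqOneStep}, the functions $\sQ w(2)$ and $w(t)$, $t\le3$, are w.o.p.\ within a universal constant of $\phi$. Let $C_1$ be a universal bound for their seminorms $[\,\cdot\,]$, and let $\tau$ be the first time at which $[w]\ge C_1+1$. Set
$$
\mathcal R(t)=\one_{\{t\ge2,\ \tau>t-\bar r^2\}}\big(P_1w(t)-P_2w(t-1)\big).
$$
For $2\le t\le\tau$ we have $\sQ w(t)=P_{t-2}\sQ w(2)+\int_2^tP_{t-t'}\mathcal R(t')\,dt'$.

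On the event in the indicator, $\mathsf H(\bar r)$ gives $[w]\lesssim1$ up to time $t$, w.o.p. So \eqref{EqOneStep} allows $B_0\lesssim\Lambda^{-10}$. The bracket in $\mathcal R$ is the derivative of $\delta\Phi(t)$ with respect to $u(t-r^2)$, in the direction $w(t-r^2)$. Propositions \ref{PropIBP} and \ref{PropPhi} therefore allow $B(r)=\delta^{0.99}r^{-1/2}$. Note that $\sum_rrB(r)\lesssim\delta^{0.1}$ and $LB(\bar r)\le\delta^{0.04}$.

Apply Lemma \ref{LemAverage} with $r_0=\ell$, first to the heat kernel and then to its increments over distances at most $1$. The latter have $L^1$ norm $O((1+t-t')^{-1/2})$. We find w.o.p., for $t\le L^2$,
$$
\Big\|\int_2^tP_{t-t'}\mathcal R(t')\,dt'\Big\|\lesssim\Lambda^{-6}\sqrt t,\qquad\Big[\int_2^tP_{t-t'}\mathcal R(t')\,dt'\Big]\lesssim\Lambda^{-6}.
$$
Finally $\|w(t+1)-\sQ w(t)\|\lesssim\Lambda^{-10}$ for $2\le t\le\tau$, by \eqref{EqOneStep}. Hence $[w]\le C_1+o(1)$ up to time $\tau\wedge L^2$. So $\tau>L^2$ w.o.p., and $\mathsf H(L)$ follows.
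\end{Dem}

Starting from $\mathsf H(\ell)$, a bounded number of steps leads to the largest scale $\bar r\le\delta^{-1.78}$. We fix this $\bar r$, the corresponding $\bar c$, and $L\asymp\delta^{-1.84}$. By \eqref{EqHeight} we have $U_r\prec r^{1/2}+\mu r\prec r^{1/2}$ for $r\le\bar r$ and tame data. Observables with $\mathsf b\ne0$ are now allowed.

\subsection{The counterterms}

Fix a scale $r_+\asymp\delta^{-1.4}$ and set $c_0=\E\Phi_\ell-\sa\,\E\hat X^2$.

\begin{prop}\label{PropBG}
There are deterministic $c,\alpha\prec\mu$ such that the observable with $\mathsf b=\sa$ and
\begin{equation}\label{EqG}
\cG=\Phi-\sa\hat q^2-c_0-c-\alpha\hat q
\end{equation}
satisfies $\E_{-r^2}O_r[\psi]\prec r^{-3/2}$, for all scales $r\le r_+$ and all tame $\psi$. If $F$ is even and $\rho$ is even in $x$, then $\alpha=0$.
\end{prop}

\begin{Dem}
Consider the three-parameter family $\cG=g(\Phi-\sa\hat q^2-c_0)-c-\alpha\hat q$. Write
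$$
O_\ell[0]=\cG^0+\mathsf D_*,\qquad\cG^0=g\big(\Phi_\ell-\sa\hat X(0)^2-c_0\big)-c-\alpha\hat X(0).
$$
Both terms are $\ell$-local. We impose
\begin{equation}\label{EqCounterterms}
c=\fs_0(\mathsf D_*)+\sum_{\ell\le r<r_+}\fs_0(\mathsf D_r),\qquad\alpha=\fs_1(\mathsf D_*)+\sum_{\ell\le r<r_+}\fs_1(\mathsf D_r).
\end{equation}
These are two homogeneous linear equations in $(g,c,\alpha)$, so they have a solution with $\max(|g|,|c|,|\alpha|)=1$. In the symmetric case we take $\alpha=0$. The second equation then holds automatically, because the reflection $x\mapsto-x$ preserves the observables and changes the sign of $\xi(e_r)$.

By \eqref{EqDuhamel} we have $\mathsf D_*\prec\delta$. Since $\varrho$ has unit integral, $\E_{-r^2}\hat X(0)=\mathsf p_r+O_\prec(r^{-3/2})$, and therefore $\E_{-r^2}\hat X(0)^{\diamond2}=\mathsf p_r^{\diamond2}+O_\prec(r^{-2})$. Apply Lemma \ref{LemStroock} with $k=3$ to $\Phi_\ell$. By \eqref{EqTuning} the terms in $\mathsf p_r^{\diamond2}$ cancel, and
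$$
\E_{-r^2}\cG^0=-c-\alpha\,\mathsf p_r+O_\prec(r^{-3/2}).
$$

Suppose that the hypothesis of Corollary \ref{CorStep} holds up to the scale $r_+$, with $\gamma=3/2$ and some $A$. It does for $A=r_+^{3/2}$. Then $\mathsf D_r\prec A\mu/r$. In \eqref{EqTelescope}, apply Lemma \ref{LemStroock} with $k=2$ to $\mathsf D_*$ and the $\mathsf D_{r'}$. By \eqref{EqCounterterms}, only the coefficients of the scales $r'\ge r$ remain. Thus
$$
\E_{-r^2}O_r[0]\prec r^{-3/2}+\frac\delta r+\sum_{r'<r}\frac{A\mu}{r'}\,\frac{r'}r+\sum_{r'\ge r}\frac{A\mu}{r'}\Big(\frac{r'}r\Big)^{1/2}\prec r^{-3/2}\big(1+A\mu r_+^{1/2}\big).
$$
Corollary \ref{CorStep} extends this to tame data. As $\mu r_+^{1/2}\asymp\delta^{0.2}$, a bounded number of iterations gives $A=1$. Now \eqref{EqCounterterms} yields $c,\alpha\prec\mu$. Hence $|g|=1$, and we can take $g=1$.
\end{Dem}

We define the vertical speed
\begin{equation}\label{EqSpeed}
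\mathsf C=\delta\Big(c_0+c+\frac\sa2\|\varrho\|_{L^2}^2\Big)=\delta\Big(\E\Phi_\ell+c+\frac\sa{2N}\Big)=\delta\bar c+O_\prec(\delta\mu).
\end{equation}

\subsection{Proof of convergence}

Fix $T>0$. Let $\psi$ be a deterministic smooth function of period $\delta^2N$, with $C^2$ norm bounded uniformly in $\delta$. Let $\Theta^0=(e^{\sa H}-1)/\sa$ solve
$$
(\p_t-\Delta-\delta\alpha\p)\Theta^0=\delta(1+\sa\Theta^0)\xi,\qquad H(0)=\psi(\delta^2\cdot).
$$
This is the Hopf--Cole solution, in microscopic variables and in a moving frame. For $t\le T\delta^{-4}$, the standard estimates \cite{Wa} show that $\Theta^0$ has bounded moments and that $\|\Theta^0(t,x)-\Theta^0(t,y)\|_{L^p(\Omega)}\lesssim\delta|x-y|^{1/2}$.

The variable $e^{\sa H}$ also has bounded negative moments. Indeed, Mueller \& Nualart \cite{MN} prove that the multiplicative stochastic heat equation on an interval, with Dirichlet conditions and continuous nonnegative nonzero data, has all negative moments at interior points. By comparison this applies to flat data on any circle of length at least $1$. Jensen's inequality makes the bound uniform over bounded times and couplings. Consequently, uniformly in space and time,
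\begin{equation}\label{EqKPZFacts}
|H|+e^{|\sa H|}\prec1,\qquad H(t,x)-H(t,y)\prec\delta(1+|x-y|)^{1/2}.
\end{equation}

\begin{prop}\label{PropPeriodic}
Let $u$ solve \eqref{EqU} with $u(0)=\delta^{-1}\psi(\delta^2\cdot)-P_{L^2}Y(0)$. Then w.o.p., for all $t\le T\delta^{-4}$,
$$
\|\p u(t)\|\le\mu,\qquad\|\delta(h(t)-\mathsf Ct)-H(t)\|\le\delta^{0.07}.
$$
\end{prop}

\begin{Dem}
We have $\|\p u(0)\|+\|\p^2u(0)\|\prec L^{-1/2}\asymp\delta^{0.92}$, so $u(0)$ is tame w.o.p. For $t\ge1$ set $\mathsf h=\delta(\hat h-\mathsf Ct)$, $Z=e^{\sa\mathsf h}$ and $\Theta=(Z-1)/\sa$. It\^o's formula, \eqref{EqHat} and \eqref{EqSpeed} give
\begin{equation}\label{EqTheta}
(\p_t-\Delta-\delta\alpha\p)\Theta=\delta^2Z\cG+\delta(1+\sa\Theta)\,\varrho*\xi,
\end{equation}
with $\cG$ the field \eqref{EqG}. Up to a deterministic bound $O_\prec(\delta^2)$, the difference $\mathsf h(1)-H(0)$ is Gaussian with standard deviation $O(\delta L^{1/2})$. So $\Theta(1)-\Theta^0(1)$ has moments of size $\delta^{0.08}$.

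Let $\tau$ be the first time at which $\|\p u\|\ge\mu$, or $\|\mathsf h-H\|\ge1$, or $\|Z\|\ge\delta^{-1}$. Set
$$
\mathcal R(t)=\one_{\{t\ge1,\ \tau>t-r_+^2\}}\,\big(Z(t)\wedge\delta^{-1}\big)\,\cG(t).
$$
Below, all times are at most $T\delta^{-4}$.

\textbf{The error term --} On the event in the indicator the solution stays tame up to time $t$. With $s=\max(1,t-r_+^2)$, estimates \eqref{EqHeight} and \eqref{EqSpeed} give there
$$
\mathsf h(t,x)-\mathsf h(s,x)\prec\delta r_+^{1/2}+\delta^2\mu r_+^2\prec\delta^{0.1}.
$$
So $Z(t,x)\prec1$ on that event, and $\mathcal R\prec1$. For a scale $r\le\min(r_+,\sqrt t)$, the variable $Z(t,x)e^{-\sa\delta U_r}$ is $\cF_{t-r^2}$-measurable, where $U_r$ is based at $(t,x)$. Hence $\mathcal R(t,x)$ equals w.o.p.\ the observable $O_r[u(t-r^2)]$ based at $(t,x)$, times a moderate $\cF_{t-r^2}$-measurable factor that is $\prec1$. Proposition \ref{PropBG} gives $\E_{t-r^2}\mathcal R(t,x)\prec r^{-3/2}$.

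Take a scale $r_0\asymp\delta^{-0.2}$. By Lemma \ref{LemLocal}, given $\cF_{t-r_0^2}$, the field $\mathcal R(t,\cdot)$ has range of dependence $2\Lambda^3r_0$, up to a negligible error. Cut the circle into arcs of about that length, grouped in boundedly many classes of conditionally independent ones. The Marcinkiewicz--Zygmund inequality gives
$$
\big\langle\varphi,\mathcal R(t)-\E_{t-r_0^2}\mathcal R(t)\big\rangle\prec r_0^{1/2}\|\varphi\|_{L^2}.
$$
Let $\tilde P$ be the kernel of $\p_t-\Delta-\delta\alpha\p$, for which $\|\tilde P_t\|_{L^2}^2\lesssim t^{-1/2}$. Lemma \ref{LemAverage} with $r_1=r_+$ yields
\begin{equation}\label{EqError}
\delta^2\int_1^t\tilde P_{t-t'}\mathcal R(t')\,dt'\prec\delta r_0^{3/2}+r_0^{-1/2}+\delta^2r_0^2+\delta^2r_+^{1/2}+\delta^{-2}r_+^{-3/2}\prec\delta^{0.1}.
\end{equation}

\textbf{Comparison of the linear equations --} Let $\tilde\Theta$ solve \eqref{EqTheta} with $\mathcal R$ in place of $Z\cG$ and $\tilde\Theta(1)=\Theta(1)$. It agrees with $\Theta$ up to time $\tau$. We have $\int_0^\infty\|P_t(\cdot+y)-P_t\|_{L^2}^2dt\lesssim|y|$. With the regularity of $\Theta^0$, this shows that replacing $\xi$ by $\varrho*\xi$ changes the stochastic integral in the mild equation of $\Theta^0$ by $O(\delta)$ in $L^p(\Omega)$. Let $d(t)=\sup_x\|\tilde\Theta(t,x)-\Theta^0(t,x)\|_{L^p(\Omega)}$. The Burkholder inequality and \eqref{EqError} give
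$$
d(t)^2\lesssim\delta^{0.16}+\delta^2\int_1^t(t-t')^{-1/2}d(t')^2\,dt'.
$$
By Gronwall's lemma $d(t)\lesssim\delta^{0.08}$, for every $p$. Both fields have moderate H\"older norms by Kolmogorov's criterion. With \eqref{EqKPZFacts} we obtain
\begin{equation}\label{EqClose}
\sup_{1\le t\le\tau}\|\mathsf h(t)-H(t)\|\prec\delta^{0.08}.
\end{equation}

\textbf{Removal of the stopping time --} For $1\le s\le\tau$ we have $P_1u(s)=\hat h(s)-\hat Y(s)+O_\prec(\delta)$. By \eqref{EqKPZFacts} and \eqref{EqClose}, the increment of this function between $x$ and $y$ is $\prec(L+|x-y|)^{1/2}$. Thus $\|\p P_{t-s}u(s)\|\prec L^{-1/2}$ for $L^2/2\le t-s\le L^2$. Apply \eqref{EqGradient} from each integer time $s$, on the event $s<\tau$. This gives $\|\p u(t)\|\prec\delta^{0.92}$ for $t\le\tau$, where times $t\le L^2$ are covered by $s=0$. So w.o.p.\ none of the three thresholds defining $\tau$ is reached. Since $h-\hat h\prec1$, and the first unit of time is covered by \eqref{EqDuhamel}, the proposition follows.
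\end{Dem}

\begin{Dem}[of Theorem \ref{ThmMain}]
We use the standard fact that the Hopf--Cole solution is continuous in probability, locally uniformly, with respect to its coupling constant, to uniformly bounded initial conditions converging locally uniformly, to small translations of the noise, and to a period tending to infinity. This follows from the mild equation and strict positivity.

\textbf{(a) Change of variables.} Replacing $\eps$ by a constant multiple, and rescaling $\rho$ and $F_\eps$ accordingly, does not change $a$. We may thus assume that $\rho$ is supported in $(-1/2,1/2)^2$. After translating the noise by $\eps^2/2$ in time, it is supported in $(0,1)\times(-1/2,1/2)$. For bounded $m$, the function
$$
h(t,x)=\delta^{-1}h_\eps\big(\delta^4t,\delta^2(x-\delta mt)\big)
$$
solves
\begin{equation}\label{EqSheared}
(\p_t-\Delta)h=\delta\big(F_\eps(\p h)-m\,\p h\big)+\rho^m*\xi,\qquad\rho^m(t,x)=\rho(t,x-\delta mt),
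\end{equation}
where $\xi$ now denotes the rescaled and sheared white noise. On the circle take $N=\delta^{-2}$. On the line take $N=\delta^{-30}$, and apply the preceding sections to the periodization of the restriction of $\xi$ to $|x|\le N/2$.

For a large constant $K$ one has $\sup|X|\le K\sqrt\Lambda-1$ with probability tending to one. Choose a smooth function within $\delta^{10}$ of $F_\eps$ on $|p|\le K\sqrt\Lambda+1$. Subtract $mp$, and multiply by an even cutoff supported in that interval and equal to $1$ on $|p|\le K\sqrt\Lambda$. The resulting function $F^m$ satisfies $\|F^m\|\prec1$, by the growth assumption.

The variance of $X$ tends to $\sigma^2$. By Lemma \ref{LemCoeff} for $(F^m,\rho^m)$ and Gaussian integration by parts,
$$
\fs_1(\Phi_\ell)=\sigma^{-2}\E[\mathsf XF(\mathsf X)]-m+o(1),\qquad\fs_2(\Phi_\ell)=a+o(1),
$$
uniformly for bounded $m$; here $F$ is the limit in the theorem. For fixed $\delta$ the first coefficient is continuous in $m$. We can therefore choose a bounded $m$ for which \eqref{EqTuning} holds, and then $\sa\to a$. In the symmetric case we take $F^0$ even, and $m=0$ works by reflection. Set
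$$
V_\eps=(m+\alpha)/\delta,\qquad C_\eps=\mathsf C/\delta^3.
$$

\textbf{(b) The circle.} Let $\psi$ be smooth, with $\psi\ge h_\eps(0)+\kappa$ for some $\kappa>0$ and all small $\eps$. Let $h^\psi=Y+u$ be the solution of Proposition \ref{PropPeriodic}. With probability tending to one, $h^\psi(0)\ge h(0)$ and $|\p h^\psi|\le K\sqrt\Lambda$. Then $h^\psi+\delta^9(1+t)$ is a smooth strict supersolution of \eqref{EqSheared}, so it dominates $h$. By Proposition \ref{PropPeriodic}, the function $h_\eps(t,x-V_\eps t)-C_\eps t$ is at most the Hopf--Cole solution with coupling $\sa$ and initial condition $\psi$, plus $o(1)$. The lower bound is symmetric. Letting $\psi$ tend to $h_0$ proves the theorem on the circle.

\textbf{(c) The line.} We take $\psi$ equal to a constant outside a compact set, so that it can be periodized. Such functions can be chosen uniformly bounded and converging locally uniformly to $h_0$. It remains to localize the comparison.

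We first bound $h$ crudely. Let $y=P*(\one_{t>0}\,\rho^m*\xi)$ on the line. With probability tending to one, for $t\le T\delta^{-4}$,
$$
|\p y|\lesssim\sqrt{\log(N+|x|)},\qquad|y|\le\delta^{-2}\log(N+|x|).
$$
By the growth assumption, the functions
$$
y\pm\Big(\delta^{-2}+t(N^2+x^2)^{1/100}+\nu\sqrt{1+x^2}\Big),\qquad0<\nu\le1,
$$
are then a strict supersolution and a strict subsolution of \eqref{EqSheared}. They enclose $h$, because $h=o(|x|)$. Letting $\nu\to0$ gives $|h|\le\delta^{-5}$ for $|x|\le N$.

Next let $\chi\ge0$ be smooth and $N$-periodic, with $|\chi'|,|\chi''|\le1$, with $\chi=0$ on $|x|\le\delta^{-5}$, and with $\chi(\pm N/4)\ge N/8$. For $\nu\in[0,1]$, let $u^\nu$ solve \eqref{EqU} from $u(0)+\nu\delta^{20}\chi$. The events in Lemma \ref{LemC2} and Proposition \ref{PropSmall} serve all solutions at once. As long as all the $\|\p u^\nu\|$ are at most $2\mu$, the associated diffusions therefore move by $O(1)$ in mean per unit of time. Since $\p_\nu u^\nu(t)=\delta^{20}S^\nu_{t,0}\chi$, we get
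$$
\|u^\nu(t)-u(t)-\nu\delta^{20}\chi\|\lesssim\delta^{20}(1+t)\le\delta^{15}.
$$
With \eqref{EqDuhamel} over one unit of time, this gives $\|\p u^\nu\|\le\mu+o(\mu)$. So the estimate holds up to time $T\delta^{-4}$.

The function $Y+u^1+\delta^9(1+t)$ is a strict supersolution of \eqref{EqSheared} on $|x|\le N/4$. It dominates $h$ at time $0$. It does so at $x=\pm N/4$ as well, where it is at least $\delta^{-9}$. Hence $h\le h^\psi+o(1)$ on $|x|\le\delta^{-5}$. This region contains any fixed macroscopic compact set of the moving frame, and we conclude as in (b).
\end{Dem}

We have not tried to optimize the exponents. The proof uses the Gaussian law of the noise and the maximum principle throughout, so it does not address non-Gaussian noises or smoothing operators of higher order.

\end{document}
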